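\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\qp}{\mathrm{qp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Lab}{\mathrm{Lab}}
\newcommand{\Solve}{\mathtt{solve}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\canon}{\mathfrak{c}}
\newcommand{\imp}[2]{#1^{\langle#2\rangle}}
\newcommand{\app}{$\spadesuit$}

\title{Canonization of graphs and hypergraphs\\ with quasipolynomial dependence on treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

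\begin{document}
\maketitle

\begin{abstract}
We show that a canonical form of an $n$-vertex graph of treewidth less than $k$ can be computed in time $2^{(\log k)^{\Oh(1)}}\cdot n^{\Oh(1)}$. The best previous bounds were $2^{k(\log k)^{\Oh(1)}}\cdot n^{\Oh(1)}$ and $n^{(\log k)^{\Oh(1)}}$ for testing isomorphism, and $2^{\Oh(k^2\log k)}\cdot n^{\Oh(1)}$ for fixed-parameter canonization. The proof combines two new algorithms:
\begin{itemize}
\item a polynomial-time construction of an isomorphism-invariant family of bags of size $\Oh(k^6)$ that contains a tree decomposition of the graph;
\item a canonization algorithm for hypergraphs, and more generally for sets of cosets, whose running time is quasipolynomial in the number of vertices and polynomial in the number of hyperedges or cosets.
\end{itemize}
The second algorithm answers a question of Babai, and the main result answers a question of Wiebking.
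\end{abstract}

\section{Introduction}

In the {\sc Graph Isomorphism} problem we are asked whether two graphs differ only in the names of their vertices. In the related {\em canonization} problem we must compute from a graph $G$ an isomorphic copy $\canon(G)$, called its {\em canonical form}, so that isomorphic graphs receive equal copies. Babai showed that both problems can be solved in quasipolynomial time~\cite{Babai16,Babai19}. For isomorphism, the bound $n^{\Oh(\log n)}$ was recently announced by Hajiaghayi and JafariRaviz~\cite{HJ26}. No polynomial-time algorithm is known.

Much work has therefore concerned restricted classes, among them graphs of small treewidth. Bodlaender~\cite{Bodlaender90} tested isomorphism of graphs of treewidth $k$ in time $n^{\Oh(k)}$. Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh~\cite{LPPS} proved that the problem is fixed-parameter tractable, by giving a canonization algorithm with running time $2^{\Oh(k^5\log k)}\cdot n^5$. They asked whether the dependence on $k$ can be lowered to $2^{\Oh(k\log k)}$ or $2^{\Oh(k)}$. Grohe, Neuen, Schweitzer, and Wiebking~\cite{GNSW} combined their decomposition with group-theoretic methods. They obtained time $2^{\Oh(k^2\log k)}\cdot n^{\Oh(1)}$ for canonization and $2^{k(\log k)^{\Oh(1)}}\cdot n^{\Oh(1)}$ for isomorphism. Wiebking~\cite{Wiebking} then gave an isomorphism test running in time $n^{(\log k)^{\Oh(1)}}$. His bound is quasipolynomial for every $k$, but it is not a fixed-parameter bound. He asked for an algorithm with both properties, that is, for time $2^{(\log k)^{\Oh(1)}}\cdot n^{\Oh(1)}$.

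This question contains another open problem. The incidence graph of a hypergraph with $n$ vertices and $m$ hyperedges has treewidth at most $n$. A positive answer thus gives an isomorphism test for hypergraphs that is quasipolynomial in $n$ and polynomial in $m$, and the existence of such a test was asked by Babai~\cite{Babai18}. The known bounds are $2^{\Oh(n)}$, due to Luks~\cite{Luks99}, and $(n+m)^{(\log n)^{\Oh(1)}}$, due independently to Neuen~\cite{Neuen} and Wiebking~\cite{Wiebking}.

\paragraph*{Our results.} We answer both questions positively. All our algorithms are deterministic.

\begin{theorem}\label{main:iso}
Isomorphism of two $n$-vertex graphs, at least one of which has treewidth less than $k$, can be decided in time $2^{(\log k)^{\Oh(1)}}\cdot n^{\Oh(1)}$.
\end{theorem}

The same bound holds for canonization. Neither algorithm needs to be told the value of $k$.

\begin{theorem}\label{main:canon}
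There is an algorithm that computes, for every graph $G$, a canonical form $\canon(G)$ and an isomorphism from $G$ to $\canon(G)$. On $n$-vertex graphs of treewidth less than $k$ it runs in time $2^{(\log k)^{\Oh(1)}}\cdot n^{\Oh(1)}$.
\end{theorem}

In particular, for some $\varepsilon>0$, graphs of treewidth at most $2^{(\log n)^\varepsilon}$ can be canonized in polynomial time. None of the earlier bounds is polynomial even for treewidth $\log n$. Since every graph has treewidth less than $n$, a polynomial dependence on $k$ would place {\sc Graph Isomorphism} in P. We do not improve the factor $n^5$ of~\cite{LPPS}: our exponent of $n$ is a larger absolute constant.

Most of the work goes into the next theorem. Labeling cosets, which are defined in Section~\ref{sec:prelims}, record the symmetries that a part of a graph induces on its boundary.

\begin{theorem}\label{main:hyper}
A canonical form and the automorphism group of a hypergraph with $n$ vertices and $m$ hyperedges can be computed in time $2^{(\log n)^{\Oh(1)}}\cdot m^{\Oh(1)}$. The same holds for a set of $m$ labeling cosets of an $n$-element set.
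\end{theorem}

For sets of cosets, the previous bounds were $2^{\Oh(n)}\cdot m^{\Oh(1)}$~\cite{SW} and $(n+m)^{(\log n)^{\Oh(1)}}$~\cite{Wiebking}.

\paragraph*{Our techniques.} We follow the plan of Otachi and Schweitzer~\cite{OS} and Lokshtanov et al.~\cite{LPPS}: compute an invariant family of candidate bags, and run a dynamic program over it. There are three obstacles to carrying out this plan within our time bound.

The first is that the invariant decompositions of~\cite{LPPS,GNSW} have bags of size exponential in $k$. They extend a boundary $S$ by minimum separators between exponentially many pairs of subsets of $S$. We show that $|S|$ pairs suffice. To select them invariantly we use {\em fractional} balanced separators, a standard relaxation in approximation algorithms (see~\cite{ENRS}). These form a convex set, so exactly one of them has minimum Euclidean norm. We read the pairs off the distances that it defines. The submodularity lemma of~\cite{LPPS} then keeps the boundaries small.

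The second obstacle is that a small bag may have very many children, whose boundaries form an arbitrary hypergraph. To canonize a hypergraph we maintain a coset of candidate labelings, as in Luks's framework~\cite{Luks82,BL83}, and shrink it until its group preserves the hyperedges. We cover the vertices by $r$ smaller sets that the group permutes as $\Alt(r)$, and view each hyperedge as a word of length $r$. If some letter occurs in at most $\sqrt m$ words, we can afford to recurse on these words. Otherwise each position carries at most $\sqrt m$ letters, and we can afford polynomially many recursive calls on single positions. The key step is then Lemma~\ref{lem:dichotomy}. It uses the Ray-Chaudhuri--Wilson inequality for designs to show that, by inspecting only polynomially many sets of positions, we either isolate a word or break the symmetry of the positions. (Fisher's inequality, its simplest case, is used to break symmetry in~\cite{Babai16}.) Both outcomes are handled by dynamic programming over subsets, in the spirit of~\cite{Luks99}. Throughout, we replace solved subinstances by their labeling cosets, a device of Schweitzer and Wiebking~\cite{SW}.

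The third obstacle is that many children may share one boundary, so that they differ only in their cosets. We reduce this case to hypergraphs. For this we prove that every proper subgroup of a permutation group $\Gamma$ is intransitive in some transitive action of $\Gamma$ of quasipolynomial degree (Lemma~\ref{lem:witness}). The images of one of its orbits then serve as hyperedges. The proof combines Babai's Unaffected Stabilizer Theorem with a commutator argument. Through the results we cite, our proofs depend on the classification of finite simple groups.

\paragraph*{Organization of the paper.} Section~\ref{sec:prelims} fixes notation and recalls known tools. Section~\ref{sec:bags} constructs the family of bags. Sections~\ref{sec:hyper} and~\ref{sec:cosets} treat hypergraphs and cosets, and do not depend on Section~\ref{sec:bags}. Section~\ref{sec:canon} derives the three theorems above, and Section~\ref{sec:conc} lists open problems. Two routine lemmas, marked with (\app), are proved in the appendix.

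\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$, and logarithms are binary. By $\qp(n)$ we denote any quantity bounded by $2^{(\log (n+2))^c}$ for an absolute constant $c$. Note that $\qp(\qp(n))$ and $\qp(n)^{\Oh(\log n)}$ are again $\qp(n)$.

\paragraph*{Separators and tree decompositions.} We identify a connected component with its vertex set. The open and closed neighborhoods of a set $Z$ are $N(Z)$ and $N[Z]$. An {\em $L$--$R$ separator} is a vertex set meeting all paths from $L$ to $R$; it may intersect $L$ and $R$. For nonadjacent vertices $x,y$, an {\em $x$--$y$ separator} must avoid $x$ and $y$. In both cases there is a unique minimum separator closest to $L$ (respectively, to $x$), and it is computable in polynomial time.

We use the standard definitions of tree decompositions and of the treewidth $\tw(G)$. As in~\cite{LPPS}, a family $\cB\subseteq 2^{V(G)}$ {\em captures} a tree decomposition if it contains all its bags. A nonempty graph of treewidth less than $k$ has a vertex of degree less than $k$.

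\begin{lemma}[\cite{RS86}]\label{lem:balanced}
If $\tw(H)<k$ and $S\subseteq V(H)$, then one can delete at most $k$ vertices from $H$ so that every remaining component contains at most $|S|/2$ vertices of $S$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 3.2 and the proof of Lemma 3.3]{LPPS}}]\label{lem:submod}
Let $S\subseteq V(H)$. For each $i$ in a finite index set, let $T_i$ be a minimum $L_i$--$R_i$ separator in $H$, where $L_i,R_i\subseteq S$ are disjoint. Then $|N(Z)|\le |S|$ for every component $Z$ of $H-(S\cup\bigcup_i T_i)$.
\end{lemma}

\paragraph*{Improved graph and atoms.} A graph is {\em $k$-complemented} if every two nonadjacent vertices $x,y$ have an $x$--$y$ separator of size less than $k$. This property passes to induced subgraphs. The {\em improved graph} $\imp{G}{k}$ arises from $G$ by joining all pairs that have no such separator. It is computable in polynomial time.

\begin{lemma}[{see \cite[Section 2]{LPPS}}]\label{lem:improved}
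The graph $\imp Gk$ is $k$-complemented. If $\tw(G)<k$, then $\tw(\imp Gk)<k$.
\end{lemma}

An {\em atom} of a graph is a maximal induced subgraph that cannot be disconnected by deleting a clique. The empty set counts as a clique.

\begin{theorem}[\cite{Leimer,BPS}]\label{thm:atoms}
An $n$-vertex graph has at most $n$ atoms, and they can be listed in polynomial time. They are the bags of a tree decomposition in which adjacent bags intersect in cliques.
\end{theorem}

\paragraph*{Labeling cosets and invariance.} We use the framework of~\cite{SW}, composing maps from right to left. Let $|V|=n$. A {\em labeling} of $V$ is a bijection $\lambda\colon V\to[n]$. A {\em labeling coset} is a set $\Lambda=\lambda\Delta$ with $\Delta\le\Sym(V)$. We call $\Delta$ the {\em group} of $\Lambda$, and $\Gamma=\lambda\Delta\lambda^{-1}\le\Sym(n)$ the {\em type} of $\Lambda$. Neither depends on the choice of $\lambda\in\Lambda$, and $\Lambda=\Gamma\lambda$. For $K\le\Gamma$, the coset $\Lambda$ is partitioned into $|\Gamma:K|$ subcosets of type $K$. For $S\subseteq V$, the coset of all labelings mapping $S$ onto $[|S|]$ is denoted by $\Lab(V;S)$, and $\Lab(V)=\Lab(V;\emptyset)$. Groups are given by generators, and cosets by generators and a representative.

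An {\em object} over $V$ is built by forming finite sets and tuples from elements of $V$, labeling cosets of $V$, and constants (integers or strings). Its {\em size} is the length of its encoding. A bijection $\sigma\colon V\to V'$ acts on objects: it sends $\Lambda$ to $\Lambda\sigma^{-1}$ and leaves constants unchanged. Objects over $[n]$ carry a linear order that can be evaluated in polynomial time~\cite{SW}. An algorithm is {\em invariant} if its output does not depend on how the input is encoded, and applying a bijection to the input applies the same bijection to the output.

\begin{definition}
A labeling coset $\Lambda$ {\em fixes} an object $X$ if every element of its group maps $X$ to itself. In this case $\lambda(X)$ is the same for all $\lambda\in\Lambda$, and we denote it by $\Lambda(X)$.
\end{definition}

If an invariant algorithm maps every $X$ to a coset $\Lambda$ fixing $X$, then $\Lambda(X)$ is a canonical form. Moreover, the group of $\Lambda$ is the full automorphism group of $X$, because by invariance every automorphism of $X$ preserves $\Lambda$.

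Bijections do not change the type of a coset. Also, a group $\Gamma\le\Sym(n)$ has a standard generating set, computable in polynomial time: for all $i,j$ take the lexicographically least element that fixes $1,\dots,i-1$ and maps $i$ to $j$, if there is one. We always pass to this generating set before computing with a type. {\em Hence deterministic choices made while computing with types do not affect invariance.}

We use Babai's canonization algorithm in the following form.

\begin{theorem}[{\cite{Babai19}; see \cite[Section 3]{Wiebking}}]\label{thm:babai}
There are invariant algorithms for the following tasks.
\begin{enumerate}[(a)]
\item Given labeling cosets $\Lambda,\Theta$ of $V$, compute in time $\qp(n)$ a labeling coset $\Lambda\sqcap\Theta$ whose group is the intersection of their groups.
\item Given a set $J$ of labeling cosets of $V$, compute in time $\qp(n+|J|)$ a labeling coset fixing $J$.
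\end{enumerate}
\end{theorem}

We may assume that $\Lambda\sqcap\Theta\subseteq\Lambda$. Indeed, if $\Xi$ is the output in (a), then $\Lambda\xi^{-1}\subseteq\Sym(n)$ is the same for all $\xi\in\Xi$. We take its least element $\pi$ and return $\pi\Xi$. Part (a) also lets us compute setwise stabilizers in time quasipolynomial in the degree.

Suppose that $\Lambda_i$ fixes $X_i$ for $i\in[p]$. The {\em rank} $c_i$ is the position of $\Lambda_i(X_i)$ in the sorted list of the distinct objects $\Lambda_j(X_j)$. The next lemma is a form of object replacement~\cite{SW}.

\begin{lemma}[\app]\label{lem:merge}
Every labeling coset that fixes $\{(c_i,\Lambda_i):i\in[p]\}$ also fixes $\{X_i:i\in[p]\}$. Such a coset can be computed invariantly from the set of pairs $(X_i,\Lambda_i)$ in polynomial time, plus at most $p$ applications of each part of Theorem~\ref{thm:babai}, with $|J|\le p$.
\end{lemma}

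We call this operation {\em merging}. If the $X_i$ are sets, then the merged coset also fixes their union. Theorem~\ref{thm:babai}(b) makes merging affordable only for $p\le\qp(n)$. Sections~\ref{sec:hyper} and~\ref{sec:cosets} remove this restriction.

\paragraph*{Permutation groups.} We freely use the polynomial-time algorithms for orbits, membership, pointwise stabilizers, kernels, and preimages~\cite{Seress}. The following consequence of Cameron's classification of large primitive groups is also the starting point of Babai's algorithm.

\begin{theorem}[{\cite{Cameron,Maroti,BLS}; see \cite[Section 3]{Babai16}}]\label{thm:cameron}
Let $\Gamma$ be a transitive group of degree between $2$ and $n$. In time $\qp(n)$ one can find a subgroup $\Gamma_1$ of index $\qp(n)$ and a $\Gamma_1$-invariant partition of the domain into at least two blocks of equal size, such that one of the following holds:
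\begin{enumerate}[(a)]
\item $\Gamma_1$ maps every block to itself;
\item the blocks are explicitly identified with the $j$-subsets of $[r]$, where $5\le r\le n$ and $1\le j\le r/2$, and $\Gamma_1$ acts on them through an epimorphism $\varphi\colon\Gamma_1\to\Alt(r)$.
\end{enumerate}
\end{theorem}

\section{Bags of polynomial size}\label{sec:bags}

We use the parameters
\[
\tau=300k^2,\qquad \rho=k\tau^2,\qquad \zeta=9k\rho=\Oh(k^6).
\]
The next lemma replaces~\cite[Lemma 3.3]{LPPS}, in which both the bag size and the running time are exponential in $k$. Case 1 of the proof is taken from there.

\begin{lemma}\label{lem:local}
Let $H$ be $k$-complemented and let $S\subsetneq V(H)$. Assume that $|S|\le\rho$, that $S$ is not a clique, and that $H-S$ is connected and has neighborhood $S$. An invariant polynomial-time algorithm with input $(H,S,k)$ either correctly reports that $\tw(H)\ge k$, or finds a set $X$ such that
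\begin{enumerate}[(i)]
\item $X\supsetneq S$;
\item $|X|\le\zeta$;
\item $|N(Z)|\le\rho$ for every component $Z$ of $H-X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the assumptions,
\begin{equation}\label{eq:path}
\text{any two vertices of $S$ are joined by a path with no internal vertex in $S$.}
\end{equation}

\paragraph*{Case 1: $|S|\le\tau$.} For every ordered pair of nonadjacent $x,y\in S$, add to $S$ the minimum $x$--$y$ separator closest to $x$. The resulting set $X$ has size at most $\tau+(k-1)\tau^2\le\rho$, which gives (ii) and (iii). There is at least one such pair, so (i) follows from~\eqref{eq:path}.

\paragraph*{Case 2: $|S|>\tau$.} For $w\colon V(H)\to\mathbb R_{\ge0}$, let $d_w(u,v)$ be the minimum weight of a $u$--$v$ path, endpoints included. Call $w$ {\em spreading} if
\[
w(V(H))\le k\qquad\text{and}\qquad \sum_{s'\in S}\min(1,d_w(s,s'))\ge |S|/2\quad\text{for all }s\in S.
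\]
The indicator function of the set deleted in Lemma~\ref{lem:balanced} is spreading. So if no spreading function exists, we report that $\tw(H)\ge k$.

The second condition holds if and only if there are numbers $p_{s,v}\in[0,1]$ with
\[
p_{s,s}\le w(s),\qquad p_{s,v}\le p_{s,u}+w(v)\ \text{ whenever }uv\in E(H),\qquad \sum_{s'\in S}p_{s,s'}\ge|S|/2 .
\]
Indeed, the largest solution of the first two constraints is $p_{s,v}=\min(1,d_w(s,v))$. Thus the spreading functions form a projection of a polytope with a description of polynomial size. By strict convexity, exactly one of them minimizes $\sum_v w(v)^2$. It is rational, and convex quadratic programming finds it exactly in polynomial time~\cite{KTK}. From now on $w$ is this function and $d=d_w$. Being unique, $w$ is invariant.

Let $Y=\{v:w(v)\ge 1/32\}$, so that $|Y|\le 32k$. If $Y\not\subseteq S$ and every component $Z$ of $H-(S\cup Y)$ has $|N(Z)|\le|S|$, we return $X=S\cup Y$. Otherwise $H-(S\cup Y)$ has a component $Z_0$ with $|N(Z_0)|\ge|S|$; when $Y\subseteq S$, this component is $H-S$. We use $Z_0$ only in the analysis. For $s\in S$ put
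\[
L_s=\{s'\in S: d(s,s')\le 1/8\},\qquad R_s=\{s'\in S: d(s,s')\ge 1/4\},
\]
and let $T_s$ be the minimum $L_s$--$R_s$ separator closest to $L_s$. We return $X=S\cup\bigcup_{s\in S}T_s$.

Property (iii) follows from Lemma~\ref{lem:submod}. Every $L_s$--$R_s$ path has weight at least $1/8$, so there are at most $8k$ disjoint ones. By Menger's theorem $|T_s|\le 8k$, which gives (ii).

It remains to prove (i). Since $w$ is spreading, $|R_s|+(|S|-|R_s|)/4\ge|S|/2$. Hence $|R_s|\ge|S|/3>32k$ for every $s\in S$. Let $S'=N(Z_0)\setminus Y$. Then $S'\subseteq S$ and $|S'|\ge|S|-32k>256k^2$. Therefore every $s\in S'$ is joined through $Z_0$ to a vertex of $R_s\cap S'$. This path avoids $Y$ and has weight at least $1/4$, so it has an initial segment $P_s$ with $1/32\le w(P_s)<1/16$.

We have $\sum_{s\in S'}w(P_s)\ge|S'|/32$ and $w(V(H))\le k$. Thus some vertex lies on at least $|S'|/(32k)>8k$ of the segments. Their starting points are within distance $1/8$ of each other, so $|L_s|>8k$ for some $s$. For this $s$, the separator $T_s$ misses a vertex of $L_s$ and a vertex of $R_s$. By~\eqref{eq:path} it contains a vertex outside $S$.
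\end{proof}

We now use this step in the construction of~\cite[Sections 3 and 4]{LPPS}.

\begin{theorem}\label{thm:bags}
There is an invariant algorithm that, given an $n$-vertex graph $G$ and $k\in[n]$, runs in time $n^{\Oh(1)}$ and either correctly reports that $\tw(G)\ge k$, or returns a family $\cB$ of at most $n^3$ sets, each of size at most $\zeta$, that captures a tree decomposition of $G$.
\end{theorem}

\begin{proof}
Compute the atoms of $\imp Gk$. They are $k$-complemented. If we ever find that one of them has treewidth at least $k$, we report that $\tw(G)\ge k$, which is correct by Lemma~\ref{lem:improved}. In particular, we may assume that every atom has minimum degree less than $k$.

For every atom $C$ and every vertex $u$ of degree less than $k$ in $C$, we build a tree decomposition of $C$. All neighborhoods are now taken in $C$. The root bag is $N[u]$, and we process each component of $C-N[u]$. To process $Z$, apply Lemma~\ref{lem:local} to $H=C[N[Z]]$ and $S=N(Z)$. Attach the resulting bag $X$ below the bag that gave rise to $Z$, and process each component of $H-X$.

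The lemma is applicable. The bound $|S|\le\rho$ holds at the start and is maintained by (iii). The set $S$ separates $Z$ from $u$, so it is not a clique. By (i), every bag contains a vertex that lies in no earlier bag. Hence the process yields a tree decomposition of $C$ with at most $n$ bags.

Let $\cB$ consist of the bags obtained for all pairs $(C,u)$. This family is invariant. To see that it captures a decomposition, choose one $u$ for each atom. A clique is contained in some bag of every tree decomposition. We can therefore join the chosen decompositions along the cliques of Theorem~\ref{thm:atoms}. The result is a tree decomposition of $\imp Gk$, and hence of $G$.
\end{proof}

\section{The case of hypergraphs}\label{sec:hyper}

Let $W$ be a set of words with a common set of $r$ positions. For a set $I$ of positions, an {\em $I$-cell} is a maximal set of words of $W$ that agree on $I$. We need the following inequality.

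\begin{theorem}[Ray-Chaudhuri and Wilson~\cite{RW}]\label{thm:rw}
Let $\cD$ be a nonempty family of $s$-subsets of an $r$-set, where $2t\le s\le r-t$. If all $2t$-subsets lie in the same number of members of $\cD$, then $|\cD|\ge\binom rt$.
\end{theorem}

\begin{lemma}\label{lem:dichotomy}
Let $1\le|W|\le m$. There is an integer $q\le r$, depending only on $r$ and $m$, such that $\sum_{i\le q}\binom ri\le(2rm^2)^3$ and a polynomial-time algorithm does one of the following:
\begin{enumerate}[(a)]
\item it correctly reports that some $I$-cell with $|I|=q$ is a singleton;
\item it returns a number $\ell\le q$ and a family $\cF$ consisting of some, but not all, $\ell$-sets of positions.
\end{enumerate}
Outcome (b) occurs only if $r>3$. The algorithm is invariant under renaming the positions and renaming the letters at each position.
\end{lemma}

\begin{proof}
Let $t\geq 1$ be the least integer with $\binom rt>m^2$, and let $t=r$ if there is none. Put $q=\min(3t,r)$. We have $\binom ri\le m^2$ for $i<t$ and $\binom rt\le rm^2$, so there are at most $2rm^2$ sets of size at most $t$. Every set of size at most $q$ is a union of three of them. This proves the bound, and shows that (a) can be tested in polynomial time.

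Suppose that (a) fails. Then $q<r$, so $r>3t$ and $\binom rt>m^2$. Moreover, no $I$-cell with $|I|\le 3t$ is a singleton. The {\em agreement set} of two words is the set of positions where they coincide. We claim that some agreement set has size between $2t$ and $r-t$.

Take a set $I_0$ of $2t$ positions, an $I_0$-cell $Z_0$, and a word $z\in Z_0$. For $j=1,\dots,t$, proceed as follows. The $I_{j-1}$-cell $Z_{j-1}$ contains two words, and they differ at some position $i_j\notin I_{j-1}$. One of the two differs from $z$ at $i_j$. Let $I_j=I_{j-1}\cup\{i_j\}$, and let $Z_j\subseteq Z_{j-1}$ be the $I_j$-cell of that word. A word in $Z_t$ agrees with $z$ on $I_0$ and differs from it at $i_1,\dots,i_t$. This proves the claim.

Let $s$ be the least size of an agreement set in this range, and let $\cD$ be the family of all agreement sets of size $s$. Then $|\cD|\le m^2<\binom rt$. By Theorem~\ref{thm:rw}, the $2t$-sets do not all lie in the same number of members of $\cD$. We return $\ell=2t$ and the family of the $2t$-sets for which this number is largest.
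\end{proof}

The positions will be supplied by the following corollary of Theorem~\ref{thm:cameron}.

\begin{lemma}[\app]\label{lem:cover}
Let $\Gamma\le\Sym(n)$ preserve a set $A$ with $|A|\ge2$. In time $\qp(n)$ one can find a subgroup $\Gamma_1$ of index $\qp(n)$ and a family $\cC$ of at most $n$ sets with union $A$, each of size at most $\frac34|A|$, such that $\Gamma_1$ permutes $\cC$ and induces $\Alt(\cC)$ on it.
\end{lemma}

For the recursion we let hyperedges carry cosets, as in~\cite{SW,Wiebking}. Fix a ground set $V$ of size $n$.

\begin{definition}
An {\em item} is a triple $(e,c,\Lambda)$, where $e\subseteq V$, $c$ is an integer, and $\Lambda$ is a labeling coset of $V$. An {\em instance} is a pair $(A,E)$, where $A\subseteq V$ is called the {\em window}, and $E$ is a set of items whose first entries are pairwise distinct subsets of $A$.
\end{definition}

The integers $c$ will always lie in $[2^n]$, so every item has size $n^{\Oh(1)}$.

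\begin{theorem}\label{thm:hyper}
There is an invariant algorithm $\Solve(A,E)$ that, given an instance with $m$ items, computes a labeling coset of $V$ fixing $E$ in time $\qp(n)\cdot (m+1)^{\Oh(1)}$.
\end{theorem}

\begin{proof}
An item $(e,c,\Lambda)$ is fixed by $\Lambda\sqcap\Lab(V;e)$. If $m\le4$, we merge these cosets and return the result; for $m=0$ this is $\Lab(V)$. Assume now that $m\ge5$, so $|A|\ge3$. The main step is the following.

\begin{claim}\label{cl:shrink}
Let $\cA$ be a family of $r\le n$ sets with union $A$, each of size at most $\frac34|A|$. Let $\Theta$ be a labeling coset that does not fix $E$, and whose group permutes $\cA$ and induces $\Alt(\cA)$. Then a proper subcoset of $\Theta$ can be computed invariantly from $(A,E,\cA,\Theta)$ in time $\qp(n)\cdot m^{\Oh(1)}$, plus
\begin{itemize}
\item at most $n$ {\em narrow} calls of $\Solve$, with at most $m$ items and a window of size at most $\frac34|A|$;
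\item at most $n^{\Oh(1)}\cdot m^7$ {\em small} calls of $\Solve$, with at most $\sqrt m$ items and a window contained in $A$.
\end{itemize}
\end{claim}

\begin{proof}
Let $\Delta$ be the group of $\Theta$. It suffices to compute a coset $\Xi$ that fixes some object not preserved by $\Delta$, for then we can return $\Theta\sqcap\Xi$.

We find the largest $\Delta$-invariant subset of $E$ by repeatedly discarding items that some generator maps outside the current set. Let $W\subseteq E$ be its complement. Then $W\ne\emptyset$, and
\begin{equation}\label{eq:noinv}
\text{no nonempty subset of $W$ is preserved by $\Delta$.}
\end{equation}
Regard an item $(e,c,\Lambda)\in W$ as a word whose positions are the sets $B\in\cA$ and whose letter at $B$ is $e\cap B$. Distinct items give distinct words, because $\cA$ covers $A$.

We shall use the following operation. Let $X_1,\dots,X_p\subseteq W$ be sets indexed by distinct letters $e_1,\dots,e_p\subseteq B$, and suppose that we have cosets $\Lambda_i$ fixing them, with ranks $c_i$. To {\em merge along $B$} means to call $\Solve(B,\{(e_i,c_i,\Lambda_i):i\in[p]\})$. By Lemma~\ref{lem:merge}, the result fixes $\bigcup_i X_i$.

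Call a $\{B\}$-cell {\em light} if it has at most $\sqrt m$ elements. Apply Lemma~\ref{lem:dichotomy} to $W$, and use the first of the following cases that applies.

\paragraph*{Case 1: there is a light cell.} For every $B\in\cA$ and every light $\{B\}$-cell $Z$, make the small call $\Solve(A,Z)$. There are at most $rm$ such calls. For every $B$, merge the results along $B$. This is a narrow call, and it gives a coset fixing the union of the light $\{B\}$-cells. Finally, merge these $r$ cosets by Lemma~\ref{lem:merge}. The result $\Xi$ fixes the union of all light cells, and we are done by~\eqref{eq:noinv}.

\paragraph*{Case 2: outcome (a) occurs.} As no cell is light, fewer than $\sqrt m$ letters occur at each position. For $I\subseteq\cA$ with $|I|\le q$ and an $I$-cell $Z$, define
\[
F(I,Z)=\{y\in Z:\ \{y\}\text{ is an $I'$-cell for some $I'\supseteq I$ with $|I'|=q$}\}.
\]
We compute a coset fixing each $F(I,Z)$, in order of decreasing $|I|$, and store it in a table. If $|I|=q$, then $F(I,Z)$ has at most one item and we proceed as for $m\le 4$. If $|I|<q$, then
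\[
F(I,Z)=\bigcup_{B\in\cA\setminus I}\ \bigcup_{Z'}F(I\cup\{B\},Z'),
\]
where $Z'$ ranges over the $(I\cup\{B\})$-cells contained in $Z$. These cells have distinct letters at $B$. So the inner union is handled by merging along $B$, which is a small call. The outer union has at most $r$ terms and is handled by Lemma~\ref{lem:merge}.

The table has at most $(2rm^2)^3\cdot m$ entries, and each needs at most $r$ small calls. Its last entry $\Xi$ fixes $F(\emptyset,W)$. This set is nonempty by (a), and we are again done by~\eqref{eq:noinv}.

\paragraph*{Case 3: outcome (b) occurs.} We have a family $\cF$ of $\ell$-subsets of $\cA$, which is an object over $V$. Since $r>3$, the group $\Alt(\cA)$ is transitive on $\ell$-subsets, so $\Delta$ does not preserve $\cF$. For $I\subseteq\cA$ with $|I|\le\ell$, let $\cF_I$ consist of the members of $\cF$ that contain $I$. We fill a table with cosets fixing the $\cF_I$.

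If $|I|=\ell$, we merge the pairs $(B,\Lab(V;B))$ for $B\in I$. The result fixes $I$, and hence $\cF_I$, which is $\emptyset$ or $\{I\}$. If $|I|<\ell$, then $\cF_I=\bigcup_{B\in\cA\setminus I}\cF_{I\cup\{B\}}$, and we merge at most $r$ earlier entries. The table has at most $(2rm^2)^3$ entries, and the last one fixes $\cF_\emptyset=\cF$.
\end{proof}

We can now describe $\Solve$. It maintains a coset $\Lambda\subseteq\Lab(V;A)$, initially $\Lab(V;A)$ itself, and repeats the following round.
\begin{enumerate}
\item Apply Lemma~\ref{lem:cover} to the type of $\Lambda$ and the set $[|A|]$, obtaining $\Gamma_1$ and $\cC$. Partition $\Lambda$ into its $\qp(n)$ subcosets $\Theta=\Gamma_1\lambda$. The family $\cA_\Theta=\lambda^{-1}(\cC)$ depends only on $\Theta$.
\item If some of these subcosets fix $E$, merge the pairs $(E,\Theta)$ over all such $\Theta$, and return the result.
\item Otherwise apply Claim~\ref{cl:shrink} to every $\Theta$ with the family $\cA_\Theta$, obtaining $\Theta'\subsetneq\Theta$. By Theorem~\ref{thm:babai}(b), compute a coset $\Xi$ fixing the set of all the $\Theta'$. Replace $\Lambda$ by $\Lambda\sqcap\Xi$.
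\end{enumerate}
In step 3, the union of the $\Theta'$ is a nonempty proper subset of $\Lambda$. The group of $\Lambda$ acts transitively on $\Lambda$, so it does not preserve this union. Hence $|\Lambda|$ is at least halved. A coset of size one fixes $E$, so there are at most $1+\log n!$ rounds. The output fixes $E$ by Lemma~\ref{lem:merge}. The only arbitrary choices are those in Lemma~\ref{lem:cover}, and they are made on a type. Thus the algorithm is invariant, by induction on the recursion.

It remains to bound the running time. For some $Q=\qp(n)$, a call with $m$ items makes at most $Q$ narrow calls and at most $Qm^7$ small calls, and spends time $Q\cdot m^{\Oh(1)}$ itself. Since $m\le2^n$, a branch of the recursion contains $\Oh(\log n)$ small calls. It also contains $\Oh(\log n)$ narrow calls. So the depth is $d=\Oh(\log n)$. After $j$ small calls at most $m^{1/2^j}$ items remain. Therefore, for each sequence of the labels ``narrow'' and ``small'', the number of calls reached by this sequence is at most
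\[
Q^d\cdot m^{7(1+\frac12+\frac14+\cdots)}=Q^d\cdot m^{14}.
\]
There are fewer than $2^{d+1}$ sequences, so the total time is $\qp(n)\cdot m^{\Oh(1)}$.
\end{proof}

\section{Reducing cosets to hyperedges}\label{sec:cosets}

Theorem~\ref{thm:hyper} merges any number of cosets, provided that they are indexed by distinct subsets of a small ground set. In this section we construct such indices for arbitrary cosets.

\subsection{Actions of small degree}

We need two known results. For $T\subseteq[r]$, we regard $\Alt(T)$ as the subgroup of $\Alt(r)$ fixing all points outside $T$.

\begin{theorem}[Unaffected Stabilizer Theorem~\cite{Babai16}]\label{thm:unaffected}
Let $\Gamma$ have degree at most $n$, and let $\psi\colon\Gamma\to\Alt(h)$ be an epimorphism, where $h>\max(8,2+\log n)$. Call a point $v$ {\em unaffected} if $\psi(\Gamma_v)=\Alt(h)$. Then $\psi$ maps the pointwise stabilizer of the set of unaffected points onto $\Alt(h)$.
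\end{theorem}

\begin{theorem}[{Jordan, Liebeck; see \cite[Theorem 5.2A]{DM}}]\label{thm:jordan}
Let $h\ge9$ and $r\ge4h$. Every subgroup of $\Alt(r)$ of index less than $\binom rh$ contains $\Alt([r]\setminus S)$ for some $S$ with $|S|<h$.
\end{theorem}

By a {\em linear section} of $\Gamma$ we mean a nontrivial elementary abelian $p$-group $D=N/N'$, where $N'<N$ are normal subgroups of $\Gamma$. We view it as a vector space over $\mathbb F_p$, on which $\Gamma$ acts by conjugation.

\begin{lemma}\label{lem:hyperplane}
Given a group $\Gamma$ of degree at most $n$ and a linear section $D=N/N'$, one can find in time $\qp(n)$ a hyperplane of $D$ whose $\Gamma$-orbit has size $\qp(n)$.
\end{lemma}

\begin{proof}
We either find the hyperplane directly, or reduce to one instance in which the largest orbit of the group on its domain is at most half as large. The reduction loses a factor $\qp(n)$ in the size of the orbit of the hyperplane. It is applied at most $\log n$ times, so the lemma follows.

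Two simplifications are always available. First, we may factor out a proper invariant subspace of $D$. Second, we may pass to a subgroup $K$ of index $q\le\qp(n)$, at the loss of a factor $q$. To justify this, let $D_K$ be the image of $N\cap K$ in $D$. If $D_K=D$, then $D\cong(N\cap K)/(N'\cap K)$ is a linear section of $K$. Otherwise $1<|D:D_K|\le q$. Then at most $q$ hyperplanes contain $D_K$, and $K$ permutes them, so we return any one of them.

\paragraph*{Step 1: making the group transitive.} Let $O_1,\dots,O_s$ be the orbits of $\Gamma$, and let $N_i$ be the pointwise stabilizer of $O_1\cup\dots\cup O_i$ in $N$. Thus $N_0=N$ and $N_s=1$. Take the first $i$ for which the image of $N_i$ in $D$ is a proper subspace. After factoring it out, we have $N_i\le N'$ and $D\cong N_{i-1}/(N_{i-1}\cap N')$. The kernel of the restriction of $N_{i-1}$ to $O_i$ is $N_i$. Hence restriction identifies $D$ with a linear section of the group induced by $\Gamma$ on $O_i$, and this identification respects conjugation. So we may assume that $\Gamma$ is transitive. Its degree is at least $2$, since $D\neq0$.

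\paragraph*{Step 2: finding an alternating quotient.} Pass to the subgroup given by Theorem~\ref{thm:cameron}, and call it $\Gamma$ again. In outcome (a) the orbits have been halved. In outcome (b) we have an epimorphism $\varphi\colon\Gamma\to\Alt(r)$ whose kernel $M$ preserves every block, so it suffices to reduce to $M$. Put $h=\max(9,\lfloor\log n\rfloor+3)$. If $r<h^2$, then $M$ has index $\qp(n)$ and we pass to it.

Assume that $r\ge h^2$. The normal subgroup $\varphi(N)$ is trivial or equal to $\Alt(r)$, so it has no nontrivial abelian quotient. Hence $(N\cap M)N'=N$. Replacing $N$ and $N'$ by their intersections with $M$, we may assume that $N\le M$.

\paragraph*{Step 3: removing the alternating quotient.} As in Babai's local certificates~\cite{Babai16}, we consider all {\em test sets} $T\subseteq[r]$ of size $h$. Apply Theorem~\ref{thm:unaffected} to the restriction of $\varphi$ to $\varphi^{-1}(\Alt(T))$. Let $R_T\le\varphi^{-1}(\Alt(T))$ be the pointwise stabilizer of the unaffected points. Then
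\[
\varphi(R_T)=\Alt(T)\qquad\text{and}\qquad gR_Tg^{-1}=R_{\varphi(g)(T)}\quad\text{for all }g\in\Gamma .
\]
In particular, $R_T$ is normalized by $M$, and by $R_{T'}$ whenever $T'\cap T=\emptyset$. Let $J_T$ be the space of linear maps on $D$ spanned by $g-1$ for $g\in R_T$. We claim that
\begin{equation}\label{eq:nil}
J_{T_1}J_{T_2}\cdots J_{T_h}=0\qquad\text{for pairwise disjoint test sets }T_1,\dots,T_h .
\end{equation}

Let $g_i\in R_{T_i}$ and $x\in N$, and write $[g,x]=gxg^{-1}x^{-1}$. The map $(g_1-1)\cdots(g_h-1)$ sends the class of $x$ to the class of $y=[g_1,[g_2,\dots,[g_h,x]\dots]]$. Suppose that $x'\in N\cap R_{T_{i+1}}\cap\dots\cap R_{T_h}$. Then $[g_i,x']$ lies in the same group, because $g_i$ normalizes it. It also lies in $R_{T_i}$, because $x'\in M$ normalizes $R_{T_i}$. By induction, $y\in R_{T_1}\cap\dots\cap R_{T_h}$.

Now let $v$ be any point. The subgroup $\varphi(\Gamma_v)$ has index at most $n<2^h\le\binom rh$ in $\Alt(r)$. By Theorem~\ref{thm:jordan} it contains $\Alt([r]\setminus S)$ for some $S$ with $|S|<h$. Some $T_i$ avoids $S$. For this test set $v$ is unaffected, so $R_{T_i}$ fixes $v$. Therefore $y$ fixes every point, which proves~\eqref{eq:nil}.

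Starting from the empty sequence, greedily append pairwise disjoint test sets $T_1,\dots,T_j$ for as long as $J_{T_1}\cdots J_{T_j}\ne0$. There are $\qp(n)$ candidates at each step, and each is checked by linear algebra. By~\eqref{eq:nil} we stop with $j<h$. Let
\[
U=[r]\setminus(T_1\cup\dots\cup T_j),\qquad D'=\sum_{T\subseteq U}J_TD,\qquad R=\langle R_T:T\subseteq U\rangle .
\]
By maximality, the nonzero space $J_{T_1}\cdots J_{T_j}$ annihilates $D'$, so $D'\ne D$. The subspace $D'$ is $M$-invariant. Thus $D/D'$ is a linear section of $M$, and we recurse on it.

Let $P\supseteq D'$ be the resulting hyperplane of $D$. The group $R$ preserves every subspace containing $D'$, so the orbits of $P$ under $M$ and under $MR$ coincide. Since $|U|\ge h$, we have $\varphi(R)=\Alt(U)$. Hence $MR$ has index at most $r^{h^2}=\qp(n)$ in $\Gamma$, as required.
\end{proof}

For nonabelian sections we rely on the following standard facts.

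\begin{theorem}\label{thm:simple}\leavevmode
\begin{enumerate}[(a)]
\item A chief series of $\Gamma\le\Sym(n)$ can be computed in polynomial time. Each chief factor is elementary abelian or is a direct product of at most $n$ isomorphic nonabelian simple groups. These simple groups, the projections onto them, and their faithful primitive representations of degree at most $n$ can also be computed in polynomial time~\cite{Luks87,KL,Seress}.
\item A nonabelian simple primitive group of degree at most $n$ either has order $n^{\Oh(\log n)}$, or is isomorphic to $\Alt(r)$ with $8\le r\le n$. In the latter case its natural action can be computed in polynomial time~\cite{Cameron,Maroti,BLS}.
\item A proper subgroup of a direct product of nonabelian simple groups projects onto a proper subgroup of some factor, or of the product of some two factors. A proper subgroup of a product of two such groups that projects onto both is the graph of an isomorphism~\cite{Scott}.
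\item For $r\ge8$, no proper subgroup of $\Alt(r)$ is $6$-transitive, and every automorphism of $\Alt(r)$ is induced by $\Sym(r)$~\cite{DM}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:witness}
Given $\Gamma\le\Sym(n)$ and a proper subgroup $\Pi<\Gamma$, one can find in time $\qp(n)$ a subgroup $K\le\Gamma$ of index $\qp(n)$ such that $K\Pi\ne\Gamma$.
\end{lemma}

\begin{proof}
In a chief series of $\Gamma$, find consecutive terms $N>N'$ with $N\Pi=\Gamma$ and $N'\Pi\ne\Gamma$. Enlarging $\Pi$, we may assume that $N'\le\Pi$. Then $\Pi_0=\Pi\cap N$ satisfies $N'\le\Pi_0<N$.

It suffices to find a subgroup $P\le N$ of index $\qp(n)$ that has $\qp(n)$ conjugates under $\Gamma$ and satisfies $P\Pi_0\ne N$. Indeed, let $\Pi_1$ be the normalizer of $P$ in $\Pi$, which we compute from the action on the conjugates. Put $K=P\Pi_1$. Then
\[
|\Gamma:K|=|N\Pi:N\Pi_1|\cdot|N\Pi_1:P\Pi_1|\le|\Pi:\Pi_1|\cdot|N:P|=\qp(n),
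\]
and $K\Pi\cap N=P\Pi\cap N=P\Pi_0\ne N$.

Suppose that $N/N'$ is abelian. Then $\Pi_0$ is normalized by both $N$ and $\Pi$, so it is normal in $\Gamma$ and equals $N'$. We let $P$ be the preimage of the hyperplane from Lemma~\ref{lem:hyperplane}. Its index is a prime not exceeding $n$.

Suppose that $N/N'$ is nonabelian. By Theorem~\ref{thm:simple}(c), there is a product $L$ of one or two simple factors such that the projection $\bar\Pi$ of $\Pi_0$ is a proper subgroup of $L$. We choose $\bar P\le L$ with $\bar P\bar\Pi\ne L$, and let $P$ be its preimage in $N$. If the factors have order $n^{\Oh(\log n)}$, we take $\bar P=1$. Otherwise they are copies of $\Alt(r)$, and $\bar P$ is the pointwise stabilizer of six points in the natural action of each factor of $L$.

In the latter case, assume that $\bar P\bar\Pi=L$. Then $\bar\Pi$ is transitive on the cosets of $\bar P$, so by part (d) it projects onto each factor. Hence there are two factors, and by parts (c) and (d) the group $\bar\Pi$ preserves a bijection between their natural domains. It is thus intransitive on the product of these domains, which contradicts transitivity on the cosets of $\bar P$.

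In both cases $|N:P|=\qp(n)$. Every conjugate of $P$ is described by at most two factors and at most twelve points, so there are $n^{\Oh(1)}$ conjugates.
\end{proof}

\subsection{Canonizing sets of cosets}

\begin{theorem}\label{thm:cosets}
There is an invariant algorithm that, given a set $J$ of $m\geq 1$ labeling cosets of an $n$-element set $V$, computes a labeling coset fixing $J$ in time $\qp(n)\cdot m^{\Oh(1)}$.
\end{theorem}

\begin{proof}
We treat the members of each type separately and combine the results with $\sqcap$, in the order of the types. So assume that all members have type $\Pi$. Our recursive procedure receives a coset $\Lambda$ of type $\Gamma\ge\Pi$ and a nonempty set $J$ of subcosets of $\Lambda$ of type $\Pi$. It returns a subcoset of $\Lambda$ fixing $J$. Initially $\Lambda=\Lab(V)$.

If $\Gamma=\Pi$, then $J=\{\Lambda\}$ and we return $\Lambda$. Otherwise take $K$ from Lemma~\ref{lem:witness} and put
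\[
\Gamma'=\{\gamma\in\Gamma: K\Pi\gamma=K\Pi\}.
\]
This is a setwise stabilizer in the action of $\Gamma$ on the right cosets of $K$, so it is computable in time $\qp(n)$. We have $\Pi\le\Gamma'$, and $\Gamma'\ne\Gamma$ because $K\Pi\ne\Gamma$. Let $\Lambda_1,\dots,\Lambda_p$ be the subcosets of $\Lambda$ of type $\Gamma'$ that contain members of $J$. They partition $J$ into sets $J_1,\dots,J_p$. Recursively compute cosets $\Theta_i\subseteq\Lambda_i$ fixing $J_i$, and let $c_i$ be their ranks.

Let $A$ be the set of the $\qp(n)$ subcosets of $\Lambda$ of type $K$, which we treat as new points. For $\Lambda_i=\Gamma'\lambda_i$ define
\[
e_i=\{x\in A: x\subseteq K\Pi\lambda_i\}.
\]
By the definition of $\Gamma'$, we have $K\Pi\lambda=K\Pi\lambda'$ if and only if $\Gamma'\lambda=\Gamma'\lambda'$. So the sets $e_i$ are well defined and pairwise distinct.

Number the right cosets of $K$ in $\Gamma$ by $n+1,\dots,n+|A|$, in the order of their least elements. Every $\lambda\in\Lambda$ extends to a labeling $\hat\lambda$ of the disjoint union $V\cup A$, which sends $x\in A$ to the number of $x\lambda^{-1}$. Every $\delta$ in the group of $\Lambda$ extends to a permutation $\hat\delta$ of $V\cup A$ by $x\mapsto x\delta^{-1}$, and $\widehat{\lambda\delta}=\hat\lambda\hat\delta$. Thus $\Theta\mapsto\hat\Theta$ is a bijection between the subcosets of $\Lambda$ and those of $\hat\Lambda$. Over the ground set $V\cup A$, compute
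\[
\hat\Theta=\hat\Lambda\sqcap\Solve\bigl(A,\{(e_i,c_i,\hat\Theta_i):i\in[p]\}\bigr),
\]
and return $\Theta$. It fixes $\{(c_i,\Theta_i):i\in[p]\}$, so by Lemma~\ref{lem:merge} it fixes $J=\bigcup_iJ_i$.

The groups $K$ and $\Gamma'$ are computed from types, so the procedure is invariant. The recursion has depth at most $\log n!$. The calls at one depth receive disjoint nonempty subsets of the original set, so there are at most $m$ of them. By Theorem~\ref{thm:hyper}, each call takes time $\qp(n+\qp(n))\cdot m^{\Oh(1)}$.
\end{proof}

As in~\cite{SW}, the result extends to all objects.

\begin{theorem}\label{thm:objects}
There is an invariant algorithm that, given an object $X$ of size $s$ over an $n$-element set $V$, computes a labeling coset fixing $X$ in time $\qp(n)\cdot s^{\Oh(1)}$.
\end{theorem}

\begin{proof}
Process the at most $s$ constituents of $X$ from the inside out. A vertex $v$ is fixed by $\Lab(V;\{v\})$, a constant by $\Lab(V)$, and a coset by itself. For a tuple, combine the cosets of its entries with $\sqcap$, in order. For a set, merge the cosets of its elements by Lemma~\ref{lem:merge}, using Theorem~\ref{thm:cosets} in place of Theorem~\ref{thm:babai}(b).
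\end{proof}

\section{Canonization}\label{sec:canon}

We now run a dynamic program over the family from Theorem~\ref{thm:bags}. The program of~\cite{LPPS} has a state for every labeling of a bag. We instead store one coset for each boundary, as in~\cite{GNSW}.

\subsection{Constructing the canonical form}

\begin{theorem}[Theorem~\ref{main:canon}, restated]
There is an algorithm that computes, for every graph $G$, a canonical form $\canon(G)$ and an isomorphism from $G$ to $\canon(G)$. On $n$-vertex graphs of treewidth less than $k$ it runs in time $\qp(k)\cdot n^{\Oh(1)}$.
\end{theorem}

\begin{proof}
Let $\kappa(G)$ be the least parameter for which the algorithm of Theorem~\ref{thm:bags} returns a family, and let $\cB$ be this family. Both are invariant and computable in polynomial time. If $\tw(G)<k$, then $\kappa(G)\le k$, so the members of $\cB$ have size $\Oh(k^6)$.

A {\em piece} is a component of $G-B$ for some $B\in\cB\cup\{\emptyset\}$. There are $\Oh(n^4)$ pieces. If $Z$ is a piece and $N(Z)\subseteq B\in\cB$, then the components of $G[Z\setminus B]$ are pieces too. We define two notions by induction on $|Z|$. A set $B\in\cB$ is {\em admissible} for $Z$ if $N(Z)\subseteq B$, $B\cap Z\ne\emptyset$, and all components of $G[Z\setminus B]$ are good. A piece is {\em good} if some set is admissible for it.

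\begin{claim}\label{cl:good}
Every component of $G$ is good.
\end{claim}

\begin{proof}
Fix a tree decomposition captured by $\cB$. We show by induction on $|Z|$ that a piece $Z$ is good whenever $N(Z)$ lies in a bag of this decomposition. The nodes whose bags meet $Z$ form a subtree. So do the nodes whose bags contain $v$, for each $v\in N(Z)$. These subtrees pairwise intersect, so by the Helly property they share a node. Its bag $B$ contains $N(Z)$ and meets $Z$. Every component of $G[Z\setminus B]$ has its neighborhood in $B$, and is good by induction.
\end{proof}

For every good piece $Z$, in order of increasing size, we compute a graph $F_Z$ on $[|N[Z]|]$ and a labeling coset $\Lambda_Z$ of $N(Z)$. They will depend invariantly on $(G,Z)$, with $F_Z$ regarded as a constant, and will satisfy:
\begin{equation}\label{eq:extend}
\text{every $\lambda\in\Lambda_Z$ extends to an isomorphism from $G[N[Z]]$ to $F_Z$.}
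\end{equation}

Put $S=N(Z)$ and let $B$ be admissible for $Z$. Let $X=B\cap N[Z]$, let $Z_1,\dots,Z_p$ be the components of $G[Z\setminus B]$, and let $S_i=N(Z_i)\subseteq X$. Let $\Lambda_i$ be the coset of those labelings of $X$ whose restriction to $S_i$ lies in $\Lambda_{Z_i}$. Let $\mu_i$ be the number of indices giving the same triple $(S_i,\Lambda_i,F_{Z_i})$ as $i$. Consider the following object over $X$:
\[
Y=\bigl(E(G[X]),\ \{(S_i,\Lambda_i,F_{Z_i},\mu_i):i\in[p]\}\bigr).
\]
Theorem~\ref{thm:objects} gives a coset $\Xi$ fixing $Y$ in time $\qp(k)\cdot n^{\Oh(1)}$. Put $\Theta_B=\Lab(X;S)\sqcap\Xi$.

We build a graph $F_{Z,B}$ using only the object $\Theta_B(Y)$. Start with the graph on $[|X|]$ given by its first entry. Go through the quadruples $(S',\Lambda',F',\mu)$ of its second entry in increasing order. For each, take the least $\pi\in\Lambda'$ and add $\mu$ new copies of $F'$. In every copy, identify the vertex $\pi(j)$ with the existing vertex $j$, for all $j\in S'$. Give the other vertices the next unused numbers, in their order in $F'$, and suppress parallel edges.

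Every $\theta\in\Theta_B$ extends to an isomorphism from $G[N[Z]]$ to $F_{Z,B}$. To see this, assign to each $Z_i$ its own copy among those added for the image of its quadruple under $\theta$. The permutation $\pi$ used for this copy lies in $\Lambda_i\theta^{-1}$, so the restriction of $\pi\theta$ to $S_i$ lies in $\Lambda_{Z_i}$. By~\eqref{eq:extend} it extends to an isomorphism from $G[N[Z_i]]$ to the copy. After the identifications, this isomorphism agrees with $\theta$ on $S_i$. As $G[N[Z]]$ is the union of $G[X]$ and the graphs $G[N[Z_i]]$, these maps combine to the required isomorphism.

Let $F_Z$ be the lexicographically least graph $F_{Z,B}$ over all admissible $B$. Let $\Lambda_Z$ be the smallest labeling coset of $S$ that contains the restrictions to $S$ of all $\Theta_B$ with $F_{Z,B}=F_Z$. The labelings of $S$ that extend to an isomorphism from $G[N[Z]]$ to $F_Z$ form a labeling coset containing these restrictions. Hence~\eqref{eq:extend} holds. All the steps are invariant.

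Finally, by Claim~\ref{cl:good} the graph $F_Z$ is defined for every component $Z$ of $G$. We let $\canon(G)$ be the disjoint union of these graphs, in sorted order. It is isomorphic to $G$ by~\eqref{eq:extend}, and by invariance it is the same for isomorphic inputs.

To output an isomorphism, we store with $\Lambda_Z$ an extension of its representative as in~\eqref{eq:extend}, and extensions of its generators to automorphisms of $G[N[Z]]$. The argument above constructs these from extensions for the pieces $Z_i$. Any other member of $\Lambda_Z$ can then be extended in polynomial time, by taking a preimage under the restriction homomorphism.

There are $n^{\Oh(1)}$ pairs $(Z,B)$, so the total time is $\qp(k)\cdot n^{\Oh(1)}$.
\end{proof}

\subsection{The remaining theorems}

\begin{proof}[Proof of Theorem~\ref{main:iso}]
Let the graphs be $G_1$ and $G_2$. If $\kappa(G_1)\ne\kappa(G_2)$, they are not isomorphic. Otherwise both values are at most $k$. The algorithm above then computes $\canon(G_1)$ and $\canon(G_2)$ in time $\qp(k)\cdot n^{\Oh(1)}$, and we compare them.
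\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:hyper}]
In both cases the input is an object $X$ of size $n^{\Oh(1)}\cdot m$. Let $\Lambda$ be the coset given by Theorem~\ref{thm:objects}. As noted in Section~\ref{sec:prelims}, $\Lambda(X)$ is a canonical form, and the group of $\Lambda$ is the automorphism group of $X$.
\end{proof}

\section{Conclusions}\label{sec:conc}

We have shown that canonization takes time quasipolynomial in the treewidth and polynomial in the size of the graph. We did not optimize either exponent. Lokshtanov et al.~\cite{LPPS} also asked for a linear dependence on $n$, and our methods do not give this. A bound of $\qp(k)\cdot n$ would require a hypergraph algorithm linear in the number of hyperedges, whereas Lemma~\ref{lem:dichotomy} already compares all pairs of them.

In view of~\cite{HJ26}, a natural target for the dependence on treewidth is $k^{\Oh(\log k)}$. Reaching it would take more than a faster black box in Theorem~\ref{thm:babai}, since our reductions themselves lose several powers of $\log k$ in the exponent.

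Finally, Theorem~\ref{thm:objects} makes no reference to treewidth, and it may be useful for other invariant decompositions along small separators. It does need a small ground set. Extending it to large bags with restricted automorphism groups could lead to similar bounds for graphs of small genus, or for graphs excluding a minor.

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Suppose that $\sigma\in\Sym(V)$ maps $(c_i,\Lambda_i)$ to $(c_j,\Lambda_j)$, and take $\lambda\in\Lambda_j$. Then $\lambda\sigma\in\Lambda_i$ and $c_i=c_j$, so
\[
\lambda(\sigma(X_i))=\Lambda_i(X_i)=\Lambda_j(X_j)=\lambda(X_j).
\]
Thus $\sigma(X_i)=X_j$, which proves the first statement. For the second, apply Theorem~\ref{thm:babai}(b) to $\{\Lambda_i:c_i=c\}$ for each rank $c$. Starting from $\Lab(V)$, combine the results with $\sqcap$ in order of increasing $c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
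Suppose first that we have a subgroup $\Gamma_1$ of index $\qp(n)$ whose orbits on $A$ have size at most $|A|/2$. Add these orbits one at a time to a set $C$, until $|C|\ge|A|/4$. Then $C$ and $A\setminus C$ both have size at most $\frac34|A|$. We take $\cC=\{C,A\setminus C\}$; here $\Alt(\cC)$ is trivial.

If $\Gamma$ itself is not such a subgroup, it has an orbit $O\subseteq A$ with $|O|>|A|/2$. Apply Theorem~\ref{thm:cameron} to the action on $O$, and let $\Gamma_1\le\Gamma$ be the preimage of the resulting subgroup. In outcome (a) the previous paragraph applies. In outcome (b), for $i\in[r]$ let $C_i$ be the union of $A\setminus O$ and all blocks whose $j$-set contains $i$. These sets are distinct, they cover $A$, and $\Gamma_1$ permutes them as $\Alt(r)$. Moreover,
\[
|C_i|=|A|-|O|+\tfrac jr|O|\le|A|-\tfrac12|O|\le\tfrac34|A|.\qedhere
\]
\end{proof}

\end{document}
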